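\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathfrak{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\grad}{\operatorname{grad}}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\begin{document}
\title{Mechanical structure of finite-dimensional estimation algebras: a proof of Mitter's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Mitter conjectured that a nonlinear filtering system with a finite-dimensional estimation algebra has affine observation functions. We prove this in every dimension, for every smooth drift, and with no rank assumption. The result holds on any complete Riemannian manifold. On $\R^n$ we also prove the strong form of the conjecture: every function in the algebra is affine. We treat the filtering equation as a mechanical control system and reduce it to a triangular form by transformations that respect this structure.
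\end{abstract}

\section{Introduction}
Consider a filtering system
\begin{equation}\tag{$\Sigma$}\label{eq:sys}
dq=f(q)\,dt+dW,\qquad dy=h(q)\,dt+dW',
\end{equation}
where $q\in\R^n$, $y\in\R^m$, the maps $f,h$ are smooth, and $W,W'$ are independent standard Brownian motions. Its \textit{estimation algebra} is the Lie algebra of differential operators generated by
\[
\left(\tfrac12\Delta+f\right)^*-\tfrac12|h|^2\qquad\text{and}\qquad h_1,\ldots,h_m .
\]
These are the coefficients of the Zakai equation, in Stratonovich form, for the unnormalized conditional density. The algebra was introduced by Brockett and Clark \cite{BC} and by Mitter \cite{Mi} as a tool for constructing finite-dimensional filters. Brockett \cite{Br} proposed to classify the cases in which it has finite dimension.

In this paper we answer a basic question of that program: can a system with nonlinear observations have a finite-dimensional estimation algebra? \textit{Mitter's conjecture} (see \cite{CY}) says that it cannot, that is, finite dimension forces all $h_a$ to be affine. Its \textit{strong form} says that all functions in the algebra are then affine.

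Ocone \cite{Oc} proved that those functions are polynomials of degree at most two. Quadratic observations were later excluded under additional assumptions on the growth of $f$ \cite{Wo}, for gradient drifts \cite{TWY}, for drifts with a constant Wong matrix $\Omega=Df-Df^T$ \cite{Ya}, and for algebras of maximal rank \cite{CY}. Here the rank is the number of independent linear functions that belong to the algebra modulo constants. Algebras of maximal rank are classified in \cite{YH}. For lower rank, see \cite{WY} for $n=2$, \cite{SY} for $n=3$ and rank two, and \cite{YJY} for rank $n-1$ and constant $\Omega$. To our knowledge, both forms of the conjecture have remained open in general. We prove both, and we prove the first on all complete Riemannian manifolds. For estimation algebras in a Riemannian setting, compare \cite{CL}.

Our approach resembles the work of Nowicki and Respondek \cite{NR} on linearization of mechanical control systems. They express linearity by covariant derivatives of vector fields on the configuration space, and they establish it in two steps. First, they normalize the vector fields by transformations that preserve the mechanical structure. Second, they show that compatibility with the connection makes the remaining coefficients triangular. Our proof has two similar steps, with finite dimension as the compatibility condition; their theorem itself is not invoked. The analogy between filtering and mechanics goes back to \cite{Mi}. Euler operators attached to quadratic functions, and the use of an elliptic equation to exclude such observations, come from \cite{Ya,CY,WY}. The main new step extends Ocone's degree-doubling argument from functions to operators of arbitrary order.

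Section \ref{sec:PS} formulates the problem geometrically. Section \ref{sec:main} proves the conjecture in Theorem \ref{thm:1} and its strong form in Theorem \ref{thm:2}. For gradient drifts, Theorem \ref{thm:3} gives necessary and sufficient conditions of the type found in \cite{NR}. Examples are in Section \ref{sec:ex}, and three auxiliary lemmas are in Section \ref{sec:apx}.

\subsection{Notation}
All objects are real and $C^\infty$-smooth. Functions act as multiplication operators.\\
$Q$ \quad a connected Riemannian manifold of dimension $n$, without boundary,\\
$\nabla$, $\Delta$ \quad its Levi-Civita connection and Laplacian,\\
$\nabla^2_{X,Y}=\nabla_X\nabla_Y-\nabla_{\nabla_XY}$ \quad the second covariant derivative,\\
$H$ \quad the kinetic energy on $T^*Q$, i.e. half the squared norm,\\
$[S,S']=ad_SS'$ \quad the commutator of operators or of vector fields,\\
$\{T,T'\}=ad_TT'$ \quad the derivative of $T'$ along the Hamiltonian flow of $T$,\\
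$\phi\circ\psi=\langle\grad\phi,\grad\psi\rangle$ \quad the symmetric product of functions.\\
Symbols are obtained by replacing derivatives with momenta. If $S,S'$ have orders at most $d,d'$ and symbols $T,T'$ of those degrees, then the symbol of $[S,S']$ of degree $d+d'-1$ is $\{T,T'\}$.

\section{Problem statement}\label{sec:PS}
A filtering system is a triple $(Q,f,h)$, where $f$ is a vector field and $h:Q\to\R^m$. The signal has generator $\frac12\Delta+f$. The map $S\mapsto-S^*$ preserves commutators and changes the sign of functions, and constants commute with everything. We may therefore replace the estimation algebra by the Lie algebra $\EE$ generated by
\[
L=\tfrac12\Delta+f-\tfrac12|h|^2,\qquad h_1,\ldots,h_m,\qquad 1 .
\]

Put $V=\frac12(\operatorname{div}f+|f|^2+|h|^2)$. The operator $L-\sum u_ah_a$ corresponds to the Hamiltonian $\frac12|p+f|^2-V-\sum u_ah_a$, and thus to the mechanical control system
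\begin{equation}\tag{$\mathcal{MS}$}\label{eq:ms}
\nabla_{\dot q}\dot q=\Omega\dot q+e+\sum_{a=1}^m g_au_a,
\end{equation}
where $\Omega=\nabla f-(\nabla f)^T$, $e=\grad V$ and $g_a=\grad h_a$. We use two kinds of transformations:
\begin{enumerate}[(i)]
\item changes of coordinates on $Q$,
\item gauge transformations $S\mapsto wSw^{-1}$, where $w$ is a positive function.
\end{enumerate}
They preserve commutators, orders, principal symbols, and the functions contained in $\EE$.

\begin{definition}
A function $\phi$ on $Q$ is affine if $\nabla\grad\phi=0$, equivalently, if it is an affine function of time along every geodesic. We denote by $\F$ the space of functions in $\EE$, and by $\A\subset\F$ the subspace of affine ones.
\end{definition}

The problem is to decide whether $\dim\EE<\infty$ implies $h_a\in\A$ and, more strongly, $\F=\A$. No local calculation can settle it.

\textbf{Example 1:} Let $w\ne0$ solve $w''+q^4w=0$, and let $Q$ be the interval between two consecutive zeros of $w$, with $w>0$ on $Q$. Take $f=w'/w$ and $h=q^2$. Then $wLw^{-1}=\frac12\partial^2$, so $\EE$ is gauge equivalent to the span of $\partial^2$, $q\partial$, $q^2$ and $1$. It has finite dimension although $h$ is not affine.

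\section{Linearity of the observations}\label{sec:main}
We start from two observations. First, $\phi\circ\psi=[[L,\phi],\psi]$, so $\F$ is closed under the symmetric product. Second, if $\dim\EE<\infty$, then the orders of its elements are bounded. Hence, if $K$ is the symbol of degree two of an element of order at most two, and $T$ is the principal symbol of any element, then
\begin{equation}\label{eq:poly}
ad_K^{\,r}T=0\quad\text{for large } r.
\end{equation}
In other words, $T$ is polynomial in time along the flow of $K$.

We call $\rho\in\F$ an \textit{idempotent} if $\rho\neq0$ and $\rho\circ\rho=2\rho$. The model is half the squared distance to a subspace of $\R^n$.

\begin{theorem}\label{thm:1}
Let $Q$ be complete. If the estimation algebra of $(Q,f,h)$ is finite-dimensional, then $\nabla g_a=0$ for $1\le a\le m$, that is, all $h_a$ are affine.
\end{theorem}

\begin{remark}\label{rem:split}
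For \eqref{eq:sys} this is Mitter's conjecture. In general, choose linear combinations $\ell_1,\ldots,\ell_r$ of the $h_a$ whose gradients form an orthonormal basis of the span of the $g_a$. These gradients are parallel, complete and commuting. Their flows give an isometry $Q\cong\R^r\times Q'$, where $Q'$ is a level set of $(\ell_1,\ldots,\ell_r)$, and $h$ becomes an affine map on the factor $\R^r$.
\end{remark}

\begin{proof}
We use Lemmas \ref{lem:fun} and \ref{lem:coord} of the Appendix. Suppose that $\F\ne\A$. By Lemma \ref{lem:fun}(ii), idempotents exist. Steps 1 and 2 apply to any of them, and only Step 4 assumes that some $h_a$ is not affine.

\textit{Step 1: normalization.} Let $\rho$ be an idempotent, $g=\grad\rho$ and $N=\rho^{-1}(0)$. By Lemma \ref{lem:coord}, $Q$ is covered by charts $(x,z)$, where $z$ is a local coordinate system on $N$ and $x$ ranges over all of $\R^k$, in which
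\[
\rho=\tfrac12|x|^2,\qquad g=x\cdot\partial_x .
\]
We call $k\ge1$ the rank of $\rho$ and denote the momenta by $(p,\zeta)$.

We have $[L,\rho]=g+\theta$, where the function $\theta=\frac12\Delta\rho+f(\rho)$ equals $k/2$ on $N$. Thus
\[
\log w=\int_0^1\left(\theta(sx,z)-\tfrac k2\right)\frac{ds}{s}
\]
defines a smooth function $w>0$ on $Q$ with $g(\log w)=\theta-k/2$. Apply the gauge transformation given by $w$ and keep the names $L$ and $\EE$. Since $\frac12\Delta+f$ annihilates constants, we obtain
\begin{equation}\label{eq:gauge}
[L,\rho]=g+\tfrac k2,\qquad \left(L+\tfrac12|h|^2\right)w=0 .
\end{equation}
In particular, $g\in\EE$.

We say that $S$ has \textit{weight} $j$ if $[g,S]=jS$. The monomial $c(z)x^\alpha\partial_x^\beta\partial_z^\gamma$ has weight $|\alpha|-|\beta|$. Let $\pi$ be the minimal polynomial of $ad_g$ on $\EE$. The coefficient $c(x,z)$ of $\partial_x^\beta\partial_z^\gamma$ in an element of $\EE$ satisfies $\pi(g-|\beta|)c=0$. So does the remainder $\tilde c$ of its Taylor expansion in $x$ to any order $M$. Therefore $t\mapsto\tilde c(\exp(t)x,z)$ solves a fixed linear equation with constant coefficients and is $O(\exp(Mt))$ as $t\to-\infty$. For large $M$ it must vanish. Hence all coefficients are polynomial in $x$, and $\EE$ is the direct sum of its weight spaces $\EE_j$, $j\in\mathbb Z$. Put $\F_j=\F\cap\EE_j$.

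Write $L=\sum_{j\ge-2}L_j$ with $L_j\in\EE_j$. Comparing weights in \eqref{eq:gauge} gives $[L_{-2},\rho]=g+k/2$ and $[L_j,\rho]=0$ for $j\ne-2$. The operator $L_{-2}$ contains only terms $c(z)\partial_x^\beta$ with $|\beta|=2$, so $L_{-2}=\frac12\Delta_x$, where $\Delta_x=\sum_i\partial_{x_i}^2$.

\textit{Step 2: the triangular form.} We claim that
\begin{equation}\label{eq:key}
0\ne S\in\EE_j,\quad [S,\rho]=0,\quad j\notin\{0,1\}
\qquad\Longrightarrow\qquad j=2\ \text{ and }\ S\in\F_2 .
\end{equation}
For such an $S$, put $S^\sharp=[S,[S,L_{-2}]]\in\EE_{2j-2}$. Then $[S^\sharp,\rho]=[S,[S,g]]=0$.

Fix a chart in which $S\ne0$. Let $d$ be the order of $S$ in $\partial_z$. Keep the terms of that order and replace $\partial_z$ by $\zeta$. This gives an operator $\hat S$ in $x$, with parameters $(z,\zeta)$. Let $d'$ be its order in $\partial_x$ and $T(x,p,z,\zeta)$ its symbol of degree $d'$. We call $(d,d')$ the type of $S$.

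The operator $S^\sharp$ has order at most $2d$ in $\partial_z$, and its terms of that order are given by $[\hat S,[\hat S,\frac12\Delta_x]]$. The latter has order at most $2d'$, with symbol of degree $2d'$ equal to
\[
T^\sharp=\left\{T,\left\{T,\tfrac12|p|^2\right\}\right\},
\]
where the brackets are taken in $(x,p)$ only. Moreover, $\{T,\rho\}=0$ and $\{x\cdot p,T\}=jT$.

Fix $(z,\zeta)$ for which the polynomial $T$ is nonzero, and suppose that $T^\sharp=0$ on $\R^{2k}$. Along the flow of $T$, the function $|x|^2$ is constant and $|p|^2$ is affine in time. Thus no trajectory escapes in finite time. An affine function that is nonnegative on $\R$ is constant, so $\{T,|p|^2\}=0$. Since $x\cdot p=\{\frac12|p|^2,\rho\}$, the Jacobi identity gives $jT=0$, a contradiction.

It follows that $S^\sharp$ is nonzero, of type $(2d,2d')$, and again satisfies the hypotheses of \eqref{eq:key}. After $r$ iterations we get a nonzero element of weight $2+2^r(j-2)$ and type $(2^rd,2^rd')$. Weights and orders in $\EE$ are bounded, so $j=2$ and $d=d'=0$. This proves \eqref{eq:key}.

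Applying \eqref{eq:key} to functions and to the $L_j$, we get
\begin{equation}\label{eq:nf}
\F=\F_0\oplus\F_1\oplus\F_2,\qquad L=\tfrac12\Delta_x+L_0+L_1+L_2,\qquad L_2\in\F_2 .
\end{equation}
Let $H_j$ be the symbol of degree two of $L_j$. Evaluating $H$ at $(sx,p/s,z,\zeta)$ gives $s^{-2}H_{-2}+H_0+sH_1\ge0$ for all real $s\ne0$. Letting $s\to\pm\infty$, we conclude that
\begin{equation}\label{eq:H}
L_1\text{ has order at most one},\qquad H=\tfrac12|p|^2+H_0,\qquad H_0\ge0 .
\end{equation}
Finally,
\begin{equation}\label{eq:zero}
S\in\EE_0,\quad [S,\rho]=0\qquad\Longrightarrow\qquad[S,L_{-2}]=0 .
\end{equation}
Indeed, $[S,L_{-2}]$ has weight $-2$ and its commutator with $\rho$ is $[S,g]=0$, so it vanishes by \eqref{eq:key}. In particular, $[L_0,L_{-2}]=0$.

\textit{Step 3: an idempotent of maximal rank.} Let $k$ be as large as possible. We show that
\begin{equation}\label{eq:max}
\A=\F_0\oplus\F_1,\qquad \{H_0,\phi\}=0\quad\text{for }\phi\in\F_1\oplus\F_2 .
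\end{equation}
Elements $\phi,\psi\in\F_0$ depend on $z$ only, so $\phi\circ\psi=[[L_0,\phi],\psi]\in\F_0$. If $\F_0\not\subset\A$, then Lemma \ref{lem:fun}(ii) gives an idempotent $\rho'\in\F_0$. Since $\rho\circ\rho'=g(\rho')=0$, the sum $\rho+\rho'$ is an idempotent. Its zero set is a nonempty, closed, proper submanifold of the connected manifold $N$. Its rank therefore exceeds $k$, a contradiction. Hence $\F_0\subset\A$.

Let $\phi=c(z)\cdot x\in\F_1$. The function
\begin{equation}\label{eq:const}
[[L_{-2},\phi],\phi]=|c(z)|^2\in\F_0
\end{equation}
is affine and nonnegative, so it is constant by completeness. Thus $|\phi|\le C\sqrt\rho$. The flows of $H$ and of $\frac12|p|^2$ are complete and commute, so the flow of $H_0$ is complete. Along it, $\rho$ is constant and $\phi$ is polynomial by \eqref{eq:poly}. Being bounded, $\phi$ is constant along this flow, that is, $\{H_0,\phi\}=0$. Consequently $ad_H^2\phi=(p\cdot\partial_x)^2\phi=0$, and $\phi$ is affine.

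Conversely, the lines $t\mapsto(tx,z)$ are geodesics, so an affine function has no component of weight two. Lastly, for $\phi\in\F_2$ the function $[[L_0,\phi],\phi]=2H_0(d\phi)$ lies in $\F_4=0$. Since $H_0\ge0$, the covector $d\phi$ is in the kernel of this quadratic form, which means that $\{H_0,\phi\}=0$. This proves \eqref{eq:max}.

\textit{Step 4: the maximum principle.} Suppose that $h_1$, say, is not affine. By Step 3, $h_1=\kappa+\ell$, where $\ell\in\A$ and $0\ne\kappa\in\F_2$. Both $\kappa$ and $d\kappa$ vanish on $N$. Lemma \ref{lem:fun}(iii) gives another idempotent, from now on denoted by $\rho$, with $\rho\circ\kappa=2\lambda\rho$ and $\lambda\ne0$. Apply Steps 1 and 2 to the original operator and this idempotent. Then $\kappa-\lambda\rho$ has weight zero, and so
\begin{equation}\label{eq:h1}
h_1-\lambda\rho\in\F_0\oplus\F_1 .
\end{equation}

Choose a chart that contains the ball $|z|\le1$; if $N$ is a point, omit $z$. For large $R$ put
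\[
s=\frac{\rho}{R^2}-2,\qquad \psi=1-s^2-|z|^2 .
\]
On the compact set $D_R=\{\psi\ge0\}$ we have $R^2\le\rho\le3R^2$. Below, $c$ and $C$ are positive constants independent of $R$.

Write $L=L'+U$, where $U=L(1)$. By \eqref{eq:nf} and \eqref{eq:h1}, $|U|\le CR^2$ and $|h|^2\ge cR^4$ on $D_R$. Since $L_0$ and $L_1$ commute with $\rho$, we have $L'(s^2)=\frac12\Delta_x(s^2)=O(R^{-2})$. The contribution of $L_0$ to $L'(|z|^2)$ depends on $z$ only, and the coefficients of $\partial_z$ in the first-order operator $L_1$ are linear in $x$. Hence
\[
|L'\psi|\le C(1+R|z|).
\]
Next, $\rho\circ z_i=0$, and the positive definite matrix $z_i\circ z_j=[[L_0,z_i],z_j]$ depends on $z$ only. This gives $\psi\circ\psi\ge c(R^{-2}s^2+|z|^2)$. Using $L(\psi^2)=2\psi L'\psi+\psi\circ\psi+U\psi^2$, we obtain on $D_R$
\[
\left(L+\tfrac12|h|^2\right)(\psi^2)\ge c\,\Theta-C\psi(1+R|z|),
\qquad \Theta=R^4\psi^2+R^{-2}s^2+|z|^2 .
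\]
One of $\psi$, $s^2$, $|z|^2$ is at least $1/3$, so $1\le3R\sqrt\Theta$. Also $\psi\le R^{-2}\sqrt\Theta$ and $|z|\le\sqrt\Theta$. Therefore $\psi(1+R|z|)\le4\Theta/R$, and for large $R$
\begin{equation}\label{eq:barrier}
\left(L+\tfrac12|h|^2\right)(\psi^2)>0\quad\text{on }D_R .
\end{equation}
The maximum $M>0$ of $\psi^2/w$ on $D_R$ is attained at an interior point. There $\psi^2-Mw$ has a local maximum equal to zero, so $(L+\frac12|h|^2)(\psi^2-Mw)\le0$ at that point. This contradicts \eqref{eq:gauge} and \eqref{eq:barrier}.
\end{proof}

Theorem \ref{thm:1} leaves the possibility that brackets of $L$ with affine observations produce a quadratic function. The next result excludes it.

\begin{theorem}\label{thm:2}
Assume that $Q$ is the Euclidean space $\R^n$ and $f$ is arbitrary, or that $Q$ is complete and $f$ is a gradient. If the estimation algebra is finite-dimensional, then every function in it is affine.
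\end{theorem}

\begin{remark}
The first case is the strong form of Mitter's conjecture. It implies, for example, that $\Omega_{ij}$ is affine whenever $q_i,q_j\in\EE$, because $[[L,q_j],[L,q_i]]=\Omega_{ij}$.
\end{remark}

\begin{proof}
Suppose that $\F\ne\A$, and apply Steps 1--3 above to an idempotent of maximal rank. Put $\F_+=\F_1\oplus\F_2$ and $\G=[L_{-2},\F_1]$. The elements of $\G$ are vector fields $c(z)\cdot\partial_x$. Since \eqref{eq:const} is constant, we have
\begin{equation}\label{eq:G}
[\G,\F_1]\subset\R,\qquad[\G,\F_2]\subset\F_1,\qquad[\G,\G]=[\G,L_{-2}]=0 .
\end{equation}
By \eqref{eq:max}, $ad_{L_0}$ preserves $\F_1$ and $\F_2$. By \eqref{eq:zero}, it then preserves $\G$.

We shall find a space $\PP\subset\EE_1$ of operators of order at most one such that
\begin{enumerate}[(P1)]
\item $L_1\in\PP$ and $[L_0,\PP]\subset\PP$,
\item $[\PP,\F_+]=0$,
\item $[\PP,[\PP,\G]]\subset\F_1$.
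\end{enumerate}
By \eqref{eq:G} and the Jacobi identity, (P2) alone implies
\begin{equation}\label{eq:PG}
[[\PP,\G],\F_+]=0 .
\end{equation}

\textit{Conditions (P1)--(P3) lead to a contradiction.} Define
\[
\mathcal W=\{S\in\EE_0:\ [S,\F_+]=0,\ [S,\PP]\subset\F_1\},\qquad
\mathcal M=\G\oplus\mathcal W\oplus\F_1 .
\]
The space $\mathcal W$ is a subalgebra. It contains $\F_0$ and, by \eqref{eq:PG} and (P3), also $[\PP,\G]$. It commutes with $\rho\in\F_2$, hence with $L_{-2}$ by \eqref{eq:zero}, and hence with $\G$. Together with \eqref{eq:G}, this shows that $\mathcal M$ is a subalgebra.

Each summand of $\mathcal M$ is invariant under $ad_{L_0}$. The other components of $L$ act as follows:
\begin{align*}
ad_{L_{-2}}&:\quad \G\to0,\qquad \mathcal W\to0,\qquad \F_1\to\G,\\
ad_{L_1}&:\quad \G\to\mathcal W,\qquad \mathcal W\to\F_1,\qquad \F_1\to0,\\
ad_{L_2}&:\quad \G\to\F_1,\qquad \mathcal W\to0,\qquad \F_1\to0 .
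\end{align*}
Thus $\R L+\mathcal M$ is a subalgebra. By Theorem \ref{thm:1} and \eqref{eq:max}, it contains all the generators of $\EE$, so $\mathcal M$ has codimension at most one. But $\rho$ and $L_{-2}$, of weights $2$ and $-2$, are independent modulo $\mathcal M$. This is the desired contradiction, and it remains to construct $\PP$.

\textit{The gradient case.} Here $L$ is formally symmetric with respect to a smooth positive density, and gauge transformations preserve this property. Then $[L,\rho]$ is skew, so $ad_g$ preserves symmetric operators. The component $L_1$ is obtained by applying a polynomial in $ad_g$ to $L$, so it is symmetric. A real symmetric operator of order at most one is a function. Hence $\PP=\F_1$ satisfies (P1)--(P3).

\textit{The Euclidean case.} Now $(x,z)$ can be taken to be Euclidean coordinates, and $H_0=\frac12|\zeta|^2$. The space $\F_1$ consists of linear forms in $x$, and $\G$ of constant vector fields. Let $\PP$ consist of all elements of $\EE_1$ of order at most one. Since $\F_3=0$, we have $[\PP,\F_2]=0$. In particular $\PP$ commutes with $\rho$, and \eqref{eq:key} gives
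\begin{equation}\label{eq:PP}
[\PP,\PP]\subset\F_2,\qquad[\PP,[\PP,L_0]]\subset\F_2 .
\end{equation}

Let $P\in\PP$ have the vector field $X=a\cdot\partial_x+b\cdot\partial_z$ and the symbol $T=a\cdot p+b\cdot\zeta$. Then $a$ is quadratic and $b$ is linear in $x$, and both are polynomial in $z$ by Lemma \ref{lem:vf}(i). By \eqref{eq:PP},
\begin{equation}\label{eq:TT}
\{T,\{T,H_0\}\}=0 .
\end{equation}
At $\zeta=0$, this reads $|\partial_z(a\cdot p)|^2=0$, so $a=a(x)$.

Suppose that $b$ has degree $d\ge2$ in $z$, with leading part $\hat b$. The contribution of $a\cdot\partial_x$ to \eqref{eq:TT} has degree at most $d-1<2d-2$ in $z$. The terms of degree $2d-2$ therefore give $\{\hat b\cdot\zeta,\{\hat b\cdot\zeta,H_0\}\}=0$ for each fixed $x$. By Lemma \ref{lem:vf}(ii), $\hat b$ is affine in $z$, a contradiction.

So $b$ is affine in $z$. Since $X$ preserves $|x|$, it is complete, and so is its cotangent lift. By \eqref{eq:TT}, the nonnegative function $H_0$ is affine in time along that lift, whence $\{T,H_0\}=0$. This proves (P1) and shows that
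\begin{equation}\label{eq:X}
X=a(x)\cdot\partial_x+\big(B(x)z+c(x)\big)\cdot\partial_z,\qquad B(x)^T=-B(x),
\end{equation}
where $B$ and $c$ are linear in $x$.

For $\phi\in\F_1$ we have $X\phi\in\F_2$, and so $X^2\phi=0$. Along the complete trajectories of $X$, the function $\phi$ is thus affine in time and bounded. Hence $X\phi=0$, which proves (P2).

For (P3), fix $v\in\G$. By \eqref{eq:G} and \eqref{eq:PP}, the expression $[P',[P,v]]$ is symmetric in $P,P'$ modulo $\F_1$. By polarization, it suffices to prove that $[P,[P,v]]$ is a function. Put
\[
Y=[X,v],\qquad Z=[X,Y];
\]
we must show that $Z=0$. By \eqref{eq:PG} and \eqref{eq:zero}, $[P,v]$ commutes with $\F_+$ and with $L_{-2}$. Therefore $Y\rho=0$ and $[Y,v]=0$, and consequently $[Z,v]=0$. Since $[P,[P,v]]\in\PP$, \eqref{eq:PP} gives $[X,Z]=0$. Bracketing this relation with $v$ gives $[Y,Z]=0$, that is, $ad_Y^2X=0$.

By \eqref{eq:X} and $Y\rho=0$, the field $Y$ is the sum of an infinitesimal rotation in $x$ and an infinitesimal isometry in $z$. After shifting the origin of $z$, we can write $Y=Y_0+\tau\cdot\partial_z$, where $Y_0$ is linear and skew, $\tau$ is constant, and the two summands commute. On polynomial vector fields of degree at most two, the first summand acts semisimply and the second nilpotently. Thus $ad_Y^2X=0$ implies $[Y_0,X]=0$, and $Z=-(B(x)\tau)\cdot\partial_z$. The equation $[X,Z]=0$ becomes
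\[
B(x)^2\tau=B(a(x))\tau .
\]
Its scalar product with $\tau$ gives $|B(x)\tau|^2=0$. Hence $Z=0$, and (P3) holds.
\end{proof}

For a gradient drift we have $\Omega=0$, and \eqref{eq:ms} has the form considered in \cite{NR}, with $m$ controls. In this case Theorem \ref{thm:2} yields a complete criterion.

\begin{theorem}\label{thm:3}
Let $Q$ be complete and let $f$ be a gradient. The estimation algebra is finite-dimensional if and only if, for $1\le a\le m$,
\begin{enumerate}[(E1)]
\item $\nabla g_a=0$,
\item $\nabla^2_{X,\,ad_e^jg_a}\,e=0$ for all vector fields $X$ and $0\le j\le n-1$.
\end{enumerate}
\end{theorem}

\begin{remark}
These are counterparts of conditions (MF3) and (MF4) of \cite{NR}. Since no feedback is available, the covariant derivatives must vanish instead of lying in a distribution. For the structure of such algebras on Euclidean space, see \cite{TWY,DTWY}.
\end{remark}

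\begin{proof}
If $f=\grad\log w$, then $wLw^{-1}=\frac12\Delta-V$, and we use this gauge. For an affine function $\phi$ and a parallel vector field $Y$,
\begin{equation}\label{eq:chain}
[L,\phi]=\grad\phi,\qquad[L,Y]=Y(V),\qquad \grad\big(Y(V)\big)=\nabla_Ye=-ad_eY .
\end{equation}
Moreover, $\nabla_X(ad_eY)=-\nabla^2_{X,Y}e$. By induction, (E1)--(E2) hold if and only if the fields $ad_e^jg_a$ are parallel for $0\le j\le n$.

\textit{Necessity.} By Theorem \ref{thm:2} and \eqref{eq:chain}, the gradients of elements of $\F$ are parallel and form an $ad_e$-invariant space. This space contains all $g_a$.

\textit{Sufficiency.} The real spans $\mathcal E^j$ of the fields $ad_e^ig_a$, $i\le j$, are nested. For $j\le n$ they consist of parallel fields, so they have dimension at most $n$. Hence $\mathcal E^j=\mathcal E^{j+1}$ for some $j\le n-1$. By \eqref{eq:chain}, the operator $L$, the fields in $\mathcal E^j$, and the functions with gradient in $\mathcal E^j$ span a Lie algebra. It contains $\EE$ and has dimension at most $2n+2$.
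\end{proof}

\section{Examples}\label{sec:ex}
\textbf{Example 1 (cont.):} The zeros of $w$ are simple, so the scale function $\int w^{-2}dq$ diverges at both ends of $Q$, and the signal never leaves $Q$. Thus completeness of the metric in Theorem \ref{thm:1} cannot be replaced by non-explosion of the signal.

\textbf{Example 2:} On $\R^3$, put $J=q_2\partial_3-q_3\partial_2$, $f=q_1J$ and $h=q_1$. Then
\[
[L,q_1]=\partial_1,\qquad[L,\partial_1]=q_1-J,
\]
and $J$ commutes with $L$, $q_1$ and $\partial_1$. Hence $\EE$ is spanned by $L,q_1,\partial_1,J,1$. The drift is quadratic, $\Omega$ is not constant, and the rank is not maximal. So finite dimension does not force $\Omega$ to be constant. By Theorem \ref{thm:1}, every non-affine observation of this signal gives an infinite-dimensional algebra.

\textbf{Example 3:} Consider a signal $dq=b(q)\,dt+\sigma(q)\,dW$ on $\R^n$, where $\sigma$ is invertible and $\|\sigma(q)\|\le C(1+|q|)$. Its generator has the form $\frac12\Delta+f$ for the complete metric $(\sigma\sigma^T)^{-1}$. Let $\Gamma^l_{ij}$ be the Christoffel symbols of that metric. Whatever the drift, finite dimension of the estimation algebra requires
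\[
\partial_i\partial_jh_a=\sum_{l=1}^n\Gamma^l_{ij}\,\partial_lh_a .
\]
By Remark \ref{rem:split}, a global change of coordinates then makes the observations linear. The same remark shows that on a compact manifold, or on a hyperbolic space of dimension at least two, only constant observations give a finite-dimensional algebra.

\section{Conclusions}
We have proved Mitter's conjecture on all complete Riemannian manifolds, and its strong form on $\R^n$. Both proofs rest on the triangular form \eqref{eq:nf}, which the presence of any non-affine function imposes on the generator. We have not classified the finite-dimensional algebras of non-maximal rank with a non-gradient drift, and Example 2 shows that such a classification must allow nonconstant $\Omega$. The strong form for non-gradient drifts on curved manifolds is also not decided here.

\section{Appendix}\label{sec:apx}
In Lemmas \ref{lem:fun} and \ref{lem:coord}, $Q$ is complete and $\dim\EE<\infty$. Part (i) below is Ocone's argument \cite{Oc}, carried out along geodesics. The last step of (ii) is the idempotent theorem of Kaplan and Yorke \cite{KY}, whose short proof we include.

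\begin{lemma}\label{lem:fun}
The algebra $(\F,\circ)$ has the following properties.
\begin{enumerate}[(i)]
\item Along every geodesic, each $\phi\in\F$ is a polynomial of degree at most two. If $\phi\notin\A$, then $\phi\circ\phi\notin\A$.
\item Every subalgebra $\mathcal B$ that contains the constants and a non-affine function contains an idempotent.
\item If $0\ne\kappa\in\F$ has a zero $1$-jet at some point, then $\rho\circ\kappa=2\lambda\rho$ for some idempotent $\rho$ and some $\lambda\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{eq:poly}, the elements of $\F$ are polynomials of bounded degree along geodesics. Let $d$ be the largest degree that occurs. Along a unit-speed geodesic, $\phi\circ\phi\ge\dot\phi^2$ for all real times. Hence $d\ge2d-2$. The same inequality proves the second assertion.

(ii) Let $\ell\in\A$ and $\phi\in\F$. Apply $ad_H^3$ to $\{\ell,\phi\}=0$. Since $ad_H^2\ell=0$ and $ad_H^3\phi=0$, we get
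\[
0=\{ad_H\ell,ad_H^2\phi\}=ad_H^2(\ell\circ\phi),
\]
so $\ell\circ\phi\in\A$. Also, $\phi\mapsto\ell\circ\phi$ is a derivation of $\circ$, because $\grad\ell$ is parallel. Fix $q_0\in Q$. These two facts show that
\[
\mathcal B^*=\{\phi\in\mathcal B:\ (\ell\circ\phi)(q_0)=0\ \text{ for all }\ell\in\A\cap\mathcal B\}
\]
is a subalgebra. Orthogonal projection in $T_{q_0}Q$ gives $\mathcal B=\mathcal B^*+(\A\cap\mathcal B)$, and clearly $\mathcal B^*\cap\A=\R$. So $\mathcal B^*/\R\ne0$ and, by (i), the quadratic map $s(\phi)=\phi\circ\phi$ of this space vanishes only at zero.

There are $\phi\ne0$ and $\lambda\ne0$ with $s(\phi)=\lambda\phi$. This is obvious in dimension one. In higher dimension, if it failed, then $s/|s|$ would be homotopic to the identity on the unit sphere of a Euclidean norm, whereas an even map has even degree. Adding a suitable constant to $2\phi/\lambda$ gives an idempotent.

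(iii) The elements of $\F$ with a zero $1$-jet at the given point form a subalgebra. Let $A_\phi$ be the Hessian of such an element at that point. By (i) and the surjectivity of the exponential map, $\phi\mapsto A_\phi$ is injective. Moreover,
\begin{equation}\label{eq:jordan}
A_{\phi\circ\psi}=A_\phi A_\psi+A_\psi A_\phi .
\end{equation}
Thus its image contains all positive powers of $A_\kappa$, and hence the orthogonal projection $\Pi$ onto the eigenspace of an eigenvalue $\lambda\ne0$. Take $\rho$ with $A_\rho=\Pi$.
\end{proof}

\begin{lemma}\label{lem:coord}
The zero set $N$ of an idempotent $\rho$ is a nonempty connected submanifold of codimension $k\ge1$. The normal exponential map $\Psi$ is a diffeomorphism of the normal bundle of $N$ onto $Q$. It satisfies $\rho(\Psi(v))=\frac12|v|^2$ and carries the Euler vector field of the fibres to $g=\grad\rho$.
\end{lemma}

\begin{proof}
We have $g(\rho)=|g|^2=2\rho$. Hence $\rho\ge0$, and the speed of a trajectory of $g$ is proportional to $\exp(t)$. So $g$ is complete, and every trajectory converges to a point of $N$ as $t\to-\infty$.

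At $q\in N$, the Hessian $A$ of $\rho$ satisfies $A^2=A$ by \eqref{eq:jordan}. Lemma \ref{lem:fun}(i) gives
\[
\rho(\exp_qv)=\tfrac12|Av|^2\qquad\text{for all }v\in T_qQ .
\]
Therefore $A\ne0$, and $N=\exp_q(\ker A)$ is a connected submanifold with $T_qN=\ker A$.

For a unit normal $v$ and $\gamma(t)=\exp_q(tv)$, $t>0$, we have $\langle g,\dot\gamma\rangle=t=|g|$, so $g=t\dot\gamma$. Thus $\Psi$ intertwines the dilations of the fibres with the flow of $g$. It is a local diffeomorphism along the zero section, and hence everywhere. It is onto because backward trajectories approach $N$. If $\Psi(v)=\Psi(v')$, then $\Psi(sv)=\Psi(sv')$ for all $s>0$, and letting $s\to0$ gives $v=v'$ by local injectivity.
\end{proof}

The charts $(x,z)$ of Section \ref{sec:main} are obtained from local orthonormal frames of the normal bundle.

\begin{lemma}\label{lem:vf}
Let $X$ be a vector field on a Euclidean space, with symbol $T=X\cdot p$.
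\begin{enumerate}[(i)]
\item If $ad_H^rT=0$ for some $r$, then $X$ is polynomial. By \eqref{eq:poly}, this applies to the vector field of every first-order element of a finite-dimensional $\EE$.
\item If $\{T,\{T,H\}\}=0$, then $X$ is an infinitesimal isometry. In particular, it is affine.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The hypothesis reads $(p\cdot\partial)^r(X\cdot p)=0$. Differentiate it in $p_i$ and then apply $p\cdot\partial$. This gives $(p\cdot\partial)^{r+1}X_i=0$ for all $p$.

(ii) Fix a point $q$, and let $D(t)$ be the derivative at $q$ of the local flow of $X$. The lifted flow sends $p$ to $D(t)^{-T}p$, and $H$ is affine in time along it. Hence
\[
\big(D(t)^TD(t)\big)^{-1}=I+tK,\qquad K=-\big(DX+DX^T\big)(q).
\]
Suppose that $K\ne0$. After replacing $X$ by $-X$ if necessary, $I+tK$ first becomes singular at some $t_*>0$. The forward existence time of the trajectory through $q$ is then at most $t_*$. However, its squared speed is
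\[
|D(t)X(q)|^2=X(q)^T(I+tK)^{-1}X(q)\le\frac{C}{t_*-t}.
\]
The trajectory thus has finite length and can be continued, a contradiction. Hence $K=0$ at every point.
\end{proof}

\end{document}
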